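# STRONG ADMISSIBILITY OF STUDENT'S CONFIDENCE INTERVAL IN LINEAR REGRESSION

Claude

*Autonomous unpublished manuscript*

Consider the linear model $y=A\beta+\sigma\varepsilon$ with $d$ unknown coefficients and unknown scale $\sigma$, and suppose that a confidence set is wanted for $p\le2$ linear functions of $\beta$. Under normal errors we prove that Student's interval ($p=1$) and the $F$ ellipse ($p=2$) are strongly admissible: a procedure whose coverage is never smaller, and whose expected volume is never larger, equals the usual one almost everywhere. This answers a question of Leeb and Kabaila [*J. R. Stat. Soc. Ser. B* **79** (2017) 801–813] for all designs, sample sizes and confidence levels. The proof averages coverage and volume with two different hierarchical priors, tuned so that the Bayes set has a simple form. When $d=p$, the result extends to all spherically symmetric errors with $2p$ moments. For multivariate $t$ errors with $\nu>p$ degrees of freedom, it holds if and only if $\nu\ge d+p$.

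**1. Introduction.** This paper asks whether Student's interval can be shortened on average, at no cost in coverage or expected length anywhere in the parameter space. We obtain three results. (a) Under normality it cannot, and neither can the $F$ ellipse for two coefficients. (b) Without nuisance coefficients, the same holds for every spherically symmetric error law satisfying a moment condition, whose order is sharp. (c) For multivariate $t$ errors the answer depends on the number of regressors, and we find the exact threshold.

For known variance the problem is classical. Joshi [8] proved that the usual set is strongly admissible for $p\le2$, while Brown [2] and Joshi [7] proved inadmissibility for $p\ge3$. See [4] for a survey.

For unknown variance, Kabaila, Giri and Leeb [10] proved strong admissibility within a class of intervals that revert to Student's interval when an auxiliary $t$ statistic is large. Leeb and Kabaila [12] allowed all procedures, for $p\le2$, but required a competitor to have no larger expected volume *conditionally on almost every value of the variance estimate*. They asked whether the unconditional expectation suffices ([12], Remark 3.5 of the arXiv version). The difference matters, because the conditional requirement excludes procedures that are longer for small variance estimates and shorter for large ones. To our knowledge the question has remained open, even for the mean of a single normal sample.

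Our priors resemble those of Maruyama and Strawderman [14], who studied ridge regression. In the isotropic case, they give the mean a normal prior with variance $\sigma^2(\lambda^{-1}-1)$ and give $\lambda$ a beta-type density on $[0,1/\gamma]$. They then tune the hierarchy until the Bayes rule takes an elementary form, which in some cases is the same for every spherical error law. We apply a similar hierarchy to the nuisance coefficients, and tune it until the Bayes set is exactly Student's.

Several other ingredients are classical. Absorbing a difference of variances into a normal prior is a device of Lehmann and Stein [13] in testing; see also [11]. Expected volume was written as an integrated probability of false coverage by Pratt [16]. Our limiting argument is a version of Blyth's [1].

Let $A$ be $N\times d$ of rank $d$, and put $n=N-d\ge1$ and $q=d-p\ge0$. Let $\varepsilon$ be spherically symmetric. An orthogonal transformation of $y$ gives the canonical form

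$$(X,V,Z)=(\theta,\tau,0)+\sigma\varepsilon,\qquad X\in\mathbb R^p,\quad V\in\mathbb R^q,\quad Z\in\mathbb R^n .\tag{1.1}$$

Here $\theta$ is a nonsingular linear image of the $p$ linearly independent functions of interest, so volumes change only by a constant factor. Write $S=|Z|^2$ and $s=|z|^2$.

As in [8, 12], a confidence procedure is a measurable function $\phi(x,v,z,t)\in[0,1]$, the probability of including $t\in\mathbb R^p$ given the data. Its coverage is $E\phi(X,V,Z,\theta)$, and its volume is $\operatorname{vol}\phi=\int\phi(X,V,Z,t)\,dt$. The usual procedure is

$$\phi_0(x,v,z,t)=1\{|x-t|^2<cs\},\tag{1.2}$$

where $nc/p>0$ is the chosen quantile of $F_{p,n}$. We call $\phi_0$ *strongly admissible* if the inequalities

$$E\phi(X,V,Z,\theta)\ge E\phi_0(X,V,Z,\theta),\tag{1.3}$$

$$E\operatorname{vol}\phi\le E\operatorname{vol}\phi_0,\tag{1.4}$$

holding for all $(\theta,\tau,\sigma)$, imply that $\phi=\phi_0$ Lebesgue almost everywhere. Throughout, $p\in\{1,2\}$ and $\gamma=1+c$.

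Section 2 constructs the priors and gives a sufficient condition for $\phi=\phi_0$. Section 3 treats normal errors, and Section 4 treats other spherical errors. The longer proofs are in the Appendix.

**2. A pair of priors with a simple Bayes set.** Fix a procedure $\phi$ and let $\Delta=\phi-\phi_0$. With expectations taken under *standard normal* $\varepsilon$, define

$$a(\theta,\tau,\sigma)=E\Delta(X,V,Z,\theta),\qquad b(\theta,\tau,\sigma)=\sigma^{-p}E[\operatorname{vol}\phi-\operatorname{vol}\phi_0].$$

We have $|a|\le1$ and $-v_0\le b\le\infty$, where $v_0=\sigma^{-p}E\operatorname{vol}\phi_0$ is a finite constant. Thus Fubini's theorem applies to $a$ and $b$ under any finite measure.

For fixed $\sigma_0$ and $0<\lambda\le1$, consider the hierarchy

$$\sigma^2=\lambda\sigma_0^2,\qquad \tau\mid\lambda\sim N_q\bigl(0,\sigma^2(\lambda^{-1}-1)I\bigr).\tag{2.1}$$

The marginal law of $V$ is $N_q(0,\sigma_0^2I)$ for every $\lambda$. We take $\lambda=1$ for coverage and $\lambda=1/\gamma$ for volume. Dropping the subscript of $\sigma_0$, this gives

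$$a_\sigma(\theta)=a(\theta,0,\sigma),\qquad b_\sigma(\theta)=E\,b\bigl(\theta,\ \sigma\sqrt{c/\gamma}\,G_q,\ \sigma/\sqrt\gamma\bigr),\tag{2.2}$$

where $G_k$ denotes a standard normal vector in $\mathbb R^k$. All our admissibility results follow from the next theorem.

THEOREM 2.1. *Let $\mu$ be a probability measure on $(0,\infty)$ with $\mu(\sigma>x)=O(x^{-p})$ as $x\to\infty$. If*

$$\int a_\sigma(\theta)\,\mu(d\sigma)\ \ge\ 0\ \ge\ \int b_\sigma(\theta)\,\mu(d\sigma)\qquad\text{for all }\theta,\tag{2.3}$$

*then $\phi=\phi_0$ almost everywhere.*

2.1. *The Bayes set.* Let $n_\sigma$ be the $N(0,\sigma^2I)$ density in the dimension of its argument. Put

$$g=e^{-|x-t|^2/(2\sigma^2)},\qquad h=e^{-cs/(2\sigma^2)},\qquad \kappa=(2\pi)^{-p/2}\gamma^{-(n+p)/2},$$

$$dm_\sigma=(2\pi\sigma^2)^{-p/2}n_\sigma(v)\,n_\sigma(z)\,dt\,dx\,dv\,dz .$$

Under the prior defining $b_\sigma(\theta)$, the data have density

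$$n_{\sigma/\sqrt\gamma}(x-\theta)\,n_\sigma(v)\,n_{\sigma/\sqrt\gamma}(z)=\gamma^{n/2}h\;n_{\sigma/\sqrt\gamma}(x-\theta)\,n_\sigma(v)\,n_\sigma(z).$$

Hence $\kappa b_\sigma(\theta)=\int\Delta\,h\,n_{\sigma/\sqrt\gamma}(x-\theta)\,dm_\sigma$. Let $\Psi\ge0$ be integrable on $\mathbb R^p$, and let $\tilde\Psi=\Psi*n_{\sigma/\sqrt\gamma}$. Since $\int\Psi a_\sigma\,d\theta=\int\Delta\,\Psi(t)g\,dm_\sigma$, we obtain

$$\int\Psi(\theta)\{\kappa b_\sigma(\theta)-a_\sigma(\theta)\}\,d\theta=\int J\,dm_\sigma,\qquad J=\Delta\,\{\tilde\Psi(x)h-\Psi(t)g\}.\tag{2.4}$$

The negative part $J^-$ has integral at most $(\kappa v_0+1)\int\Psi$, so both sides are well defined.

The set minimizing (2.4) is $\{t:\Psi(t)g>\tilde\Psi(x)h\}$. In the flat limit $\Psi\equiv1$ it becomes

$$\{t:g>h\}=\{t:|x-t|^2<cs\}.$$

This is the usual set, and it involves neither $v$ nor $\sigma$. In particular,

$$\Delta\,(h-g)=|\Delta|\,|h-g|.\tag{2.5}$$

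2.2. *Passage to the flat prior.* Let $r=3/2$ if $n=p=1$, and $r=2$ otherwise. Let $U,U'$ be independent $N_p(0,I)$ vectors, and put $D=U-U'/\sqrt\gamma$.

LEMMA 2.2. *There is a constant $K=K(n,p,c)$ such that, if $0\le\psi\in L^r(\mathbb R^p)$ and $\Psi=\psi^r$, then*

$$\int J^-\,dm_\sigma\le K\,E\Bigl[(1+|U|^{1-p})\,\|\psi(\cdot+\sigma D)-\psi\|_r^r\Bigr].$$

PROOF. See the Appendix.

LEMMA 2.3. *Let $Q$ be a finite measure on $\mathbb R^p$ with $Q(|y|>x)=O(x^{-p})$. There are $\psi_j\in L^r(\mathbb R^p)$ such that $0\le\psi_j\le1$, $\psi_j\to1$ pointwise, and*

$$\int\|\psi_j(\cdot+y)-\psi_j\|_r^r\,Q(dy)\to0 .$$

PROOF. See the Appendix.

Lemma 2.3 is a form of the recurrence of random walks in one and two dimensions [5]. The link between recurrence and admissibility is due to Brown [3]; see also Eaton [6].

PROOF OF THEOREM 2.1. Take $\sigma\sim\mu$ independent of $(U,U')$, and define

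$$Q(B)=E[(1+|U|^{1-p})1\{\sigma D\in B\}].$$

This measure is finite, and $Q(|y|>x)\le Cx^{-p}E[(1+|U|^{1-p})|D|^p]=O(x^{-p})$. Let $\psi_j$ be given by Lemma 2.3, and let $J_j$ correspond to $\Psi_j=\psi_j^r$. Integrating (2.4) against $\mu$, and using (2.3) and Lemma 2.2, gives

$$\iint J_j^+\,dm_\sigma\,\mu(d\sigma)\le\iint J_j^-\,dm_\sigma\,\mu(d\sigma)\to0 .$$

Both $\Psi_j$ and $\tilde\Psi_j$ tend to 1 pointwise. By (2.5) and Fatou's lemma,

$$\iint|\Delta|\,|h-g|\,dm_\sigma\,\mu(d\sigma)=0.$$

Each $m_\sigma$ is equivalent to Lebesgue measure, and $g\ne h$ almost everywhere. Hence $\Delta=0$ almost everywhere. □

**3. Strong admissibility under normality.** We can now answer the question of [12].

THEOREM 3.1. *Under normal errors, $\phi_0$ is strongly admissible for all $p\le2$, $q\ge0$, $n\ge1$ and $c>0$. More precisely, fix any $\sigma_0>0$ and suppose that:*

(i) *(1.3) holds at $(\theta,0,\sigma_0)$ for all $\theta$;*

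(ii) *(1.4) holds at $(\theta,\tau,\sigma_0/\sqrt{1+c})$ for all $\theta$ and $\tau$.*

*Then $\phi=\phi_0$ almost everywhere.*

PROOF. Apply Theorem 2.1 with $\mu$ the point mass at $\sigma_0$. □

REMARK. One value of $\sigma$ would not suffice, since the known-variance set for that value beats $\phi_0$ there. This is the obstacle noted in [12], whose main proposition lets the competitor depend on $\sigma$. We avoid it by comparing coverage and volume at different scales. The conditional volume inequality of [12] implies (1.4), so Theorem 3.1 contains both admissibility theorems of that paper.

One may also measure size by expected squared length, or by another power of the volume. A beta-type weight on $\lambda$ reduces this case to the preceding one.

COROLLARY 3.2. *Let $k>1$. Under normal errors, suppose that (1.3) and $E(\operatorname{vol}\phi)^k\le E(\operatorname{vol}\phi_0)^k$ hold for all parameters. Then $\phi=\phi_0$ almost everywhere.*

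PROOF. Put $l=p(k-1)/2$. We have $u^k-u_0^k\ge ku_0^{k-1}(u-u_0)$ for $u,u_0\ge0$, and $\operatorname{vol}\phi_0\propto S^{p/2}$. Therefore

$$E[S^l\operatorname{vol}\phi]\le E[S^l\operatorname{vol}\phi_0]\tag{3.1}$$

for all parameters. Fix $(\theta_0,\tau_0,\sigma_0)$. Use (2.1) for the whole vector $(\theta,\tau)$, centered at $(\theta_0,\tau_0)$, so that $(X,V)\sim N_d((\theta_0,\tau_0),\sigma_0^2I)$ for each $\lambda$. The substitution $w=1/\lambda$ gives

$$\int_0^1\lambda^{n/2-l-1}(1-\lambda)^{l-1}\,n_{\sqrt\lambda\sigma_0}(z)\,d\lambda=\Gamma(l)\,(2\sigma_0^2/s)^l\,n_{\sigma_0}(z).$$

Integrate both sides of (3.1) with this weight, using Tonelli's theorem. The factor $s^l$ cancels, and we obtain (1.4) at $(\theta_0,\tau_0,\sigma_0)$. Theorem 3.1 now applies. □

The two exponents of this weight sum to $n/2-2$. The same relation produces the simple estimators of [14], Section 2.1, under the invariant prior on the scale.

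Intervals such as those of [9] save length at some parameter values and lose it at others. The next result bounds the saving when the loss is small.

COROLLARY 3.3. *Let the errors be normal, $p=1$, $n\ge2$ and $\delta>0$. Suppose that (1.3) and $E\operatorname{vol}\phi\le(1+\delta)E\operatorname{vol}\phi_0$ hold for all parameters. Let $\ell(\theta,\tau,\sigma)=(1-E\operatorname{vol}\phi/E\operatorname{vol}\phi_0)_+$ be the relative saving. Then, for every $\sigma$,*

$$\frac1\sigma\int_{|\theta|\le\sigma/\sqrt\delta}E\,\ell(\theta,\sigma\sqrt c\,G_q,\sigma)\,d\theta\le K'\sqrt\delta,$$

*where $K'$ depends only on $n$ and $c$.*

PROOF. Take $\Psi(\theta)=\psi^2(\theta)=e^{-\sqrt\delta|\theta|/\sigma}$. Then $\int\Psi=2\sigma/\sqrt\delta$ and

$$\|\psi(\cdot+y)-\psi\|_2^2\le y^2\|\psi'\|_2^2=y^2\sqrt\delta/(2\sigma).$$

Apply (2.4) and Lemma 2.2 at scale $\sqrt\gamma\sigma$. Since $a\ge0$, they give $\int\Psi\,b_{\sqrt\gamma\sigma}\,d\theta\ge-C\sigma\sqrt\delta$ with $C=C(n,c)$. The claim follows because $b/v_0\le\delta-\ell$, and $\Psi\ge e^{-1}$ on the stated range. □

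**4. Spherically symmetric errors.** The coverage of $\phi_0$ is the same for all spherical laws with a density, so it is natural to ask whether its admissibility is equally robust. In this section (1.3) and (1.4) refer to the given error law, while $a$ and $b$ keep their normal-theory meaning.

4.1. *Models without nuisance coefficients.* As in [14], Section 2.2, a suitable prior on the scale makes the Bayes rule independent of the error law. Here we build that prior from the error law itself.

THEOREM 4.1. *Let $d=p\le2$, and let $\varepsilon$ have a spherically symmetric density with $E|\varepsilon|^{2p}<\infty$. Then $\phi_0$ is strongly admissible.*

PROOF. Let $R=|\varepsilon|$, and let $\tilde R$ be independent of $R$ with law $x^pP(R\in dx)/ER^p$. Suppose that $\phi$ satisfies (1.3) and (1.4) everywhere.

If $G_N$ is independent of $\varepsilon$, then $|G_N|\varepsilon$ and $RG_N$ have the same law. Put $\sigma=\rho|G_N|$ in (1.3) and (1.4), and average over $G_N$. Omitting the absent argument $\tau$, we get, for all $\theta$ and $\rho>0$,

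$$E\,a(\theta,\rho R)\ge0,\qquad E\,b(\theta,\rho\tilde R)=\frac{E[R^p\,b(\theta,\rho R)]}{ER^p}\le0 .$$

Average the first inequality over $\rho$ distributed as $\tilde R$, and the second over $\rho$ distributed as $R/\sqrt\gamma$. The result is (2.3), with $\mu$ the law of $R\tilde R$. Since $E(R\tilde R)^p=ER^{2p}<\infty$, Theorem 2.1 applies. □

4.2. *Multivariate $t$ errors.* Let $\varepsilon=G_N/\sqrt W$, where $W\sim\chi^2_\nu$ is independent of $G_N$ and the customary factor $\sqrt\nu$ is absorbed in $\sigma$. We assume $\nu>p$, which is the condition for $\phi_0$ to have finite expected volume.

Given $\rho=\sqrt W/\sigma$, the model is normal with scale $1/\rho$. The differences between $\phi$ and $\phi_0$ in coverage and in expected volume are therefore positive multiples of

$$\begin{aligned}\bar a(\theta,\tau,\sigma)&=\int_0^\infty a(\theta,\tau,1/\rho)\,\rho^{\nu-1}e^{-\sigma^2\rho^2/2}\,d\rho,\\ \bar b(\theta,\tau,\sigma)&=\int_0^\infty b(\theta,\tau,1/\rho)\,\rho^{\nu-p-1}e^{-\sigma^2\rho^2/2}\,d\rho.\end{aligned}\tag{4.1}$$

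THEOREM 4.2. *Let $p\le2$, and let the errors be multivariate $t$ with $\nu>p$ degrees of freedom.*

(i) *If $\nu\ge d+p$, then $\phi_0$ is strongly admissible.*

(ii) *If $\nu<d+p$, some scale equivariant procedure has strictly larger coverage and strictly smaller expected volume than $\phi_0$ at every $(\theta,\tau,\sigma)$.*

PROOF. For (i), suppose that $\phi$ satisfies (1.3) and (1.4) everywhere. Let $\mu$ be the law of $(\chi^2_{\nu-d})^{-1/2}$. Its tail is $O(x^{-(\nu-d)})$, and hence $O(x^{-p})$.

Average (1.3) with $\tau=0$ and $\sigma^{-2}=\lambda\sim\mathrm{Beta}((\nu-d)/2,\,d/2)$. Then $\rho^2=\lambda W\sim\chi^2_{\nu-d}$, which gives the first inequality in (2.3).

For the second, substitute $\rho=\sqrt\gamma/\sigma$ in (2.2). For a constant $C>0$,

$$\begin{aligned}\int b_\sigma(\theta)\,\mu(d\sigma)&=C\iint b(\theta,\tau,1/\rho)\,\rho^qe^{-\rho^2|\tau|^2/(2c)}\,\rho^{\nu-d-1}e^{-\rho^2/(2\gamma)}\,d\rho\,d\tau\\&=C\int\bar b\Bigl(\theta,\tau,\sqrt{1/\gamma+|\tau|^2/c}\Bigr)\,d\tau\le0 .\end{aligned}$$

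Theorem 2.1 proves (i). For (ii), see the Appendix. □

For example, under $t_5$ errors Student's interval is strongly admissible in models with at most four coefficients, and is dominated in models with five or more. Part (ii) also shows that Theorem 4.1 becomes false if the assumption $d=p$ is dropped, or if the moment order $2p$ is lowered.

REMARK. Part (ii) is an existence result, and we make no claim about the size of the improvement. The dominating procedure is randomized. When $n\ge2$, the ancillary direction $Z/|Z|$ can serve as the randomizer, giving a nonrandomized set. In pure location problems, the failure of admissibility without moment conditions was shown by Perng [15].

## APPENDIX

PROOF OF LEMMA 2.2. We have $\tilde\Psi(x)=E\Psi(x-\sigma U'/\sqrt\gamma)$. By Jensen's inequality,

$$J^-\le E\,[\Delta\,(w_2h-w_1g)]^-,\qquad w_1=\Psi(t),\quad w_2=\Psi(x-\sigma U'/\sqrt\gamma).$$

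Let $L=\log(g/h)$ and $\delta=|w_1-w_2|/\max(w_1,w_2)$, with $0/0=0$.

If $g\le h$, then $0\le\Delta\le1$. The negative part is at most $(w_1g-w_2h)_+\le|w_1-w_2|g$, and it vanishes unless $w_2/w_1<g/h$. If $g>h$, then $-1\le\Delta\le0$. The negative part is at most $(w_2h-w_1g)_+\le|w_1-w_2|g$, and it vanishes unless $w_1/w_2<h/g$. In both cases,

$$[\Delta\,(w_2h-w_1g)]^-\le|w_1-w_2|\,g\;1\{1-e^{-|L|}<\delta\}.\tag{A.1}$$

Under the measure $g\,dm_\sigma$, the variable $t$ has Lebesgue measure, $x=t+\sigma U$ and $s=\sigma^2S_1$, where $S_1\sim\chi^2_n$ is independent of $(U,U')$. Thus $w_2=\Psi(t+\sigma D)$ and $L=(cS_1-|U|^2)/2$. We first integrate over $S_1$, on which $w_1$, $w_2$ and $\delta$ do not depend.

If $\delta\le1/2$, the event in (A.1) implies $|cS_1-|U|^2|<4\delta$. We bound its conditional probability in three cases.

- If $p=1$ and $n\ge2$, the density of $S_1$ is bounded, so the probability is at most $C\delta$.
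- If $p=n=1$, the density of $S_1$ is decreasing, so the probability is at most $P(S_1\le8\delta/c)\le C\delta^{1/2}$.
- If $p=2$, the event implies $|\sqrt{cS_1}-|U||<4\delta/|U|$. The density of $\sqrt{S_1}$ is bounded, so the probability is at most $C\delta/|U|$.

If $\delta>1/2$, we use $1\le2\delta^{r-1}$. The probability is therefore always at most $C(1+|U|^{1-p})\delta^{r-1}$. Finally, the mean value theorem gives

$$|w_1-w_2|\,\delta^{r-1}=\frac{|w_1-w_2|^r}{\max(w_1,w_2)^{r-1}}\le r^r\,|\psi(t)-\psi(t+\sigma D)|^r .$$

Integrating over $t$, $U$ and $U'$ completes the proof. □

PROOF OF LEMMA 2.3. For $p=1$, let $\psi_j(t)=\min\{1,(1-j^{-1}\log|t|)_+\}$. Since $r>1$,

$$\|\psi_j(\cdot+y)-\psi_j\|_r^r\le j^{-r}\int\bigl|\log|1+y/t|\bigr|^r\,dt=Cj^{-r}|y| .$$

The left side is also at most

$$2\|\psi_j\|_r^r\le2j^{-r}\int_{|t|<e^j}\{\log(e^j/|t|)\}^r\,dt=C'j^{-r}e^j .$$

The tail condition gives $\int\min(|y|,e^j)\,Q(dy)=O(j)$. The integral in the lemma is thus $O(j^{1-r})$, which tends to zero.

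For $p=2$, we have $r=2$. Let $w(\xi)=|\xi|^2\log(1/|\xi|)$. For $0<|\xi|\le1/2$,

$$\int|1-e^{i\xi'y}|^2\,Q(dy)\le|\xi|^2\int_0^{2/|\xi|}2x\,Q(|y|>x)\,dx\le Cw(\xi).$$

The function $1/w$ is not integrable at the origin of $\mathbb R^2$. For $j\ge2$ we can therefore choose an annulus $B_j=\{\epsilon_j<|\xi|<1/j\}$ with $\int_{B_j}d\xi/w(\xi)=j$. Put

$$\psi_j(t)=\Bigl|\frac1j\int_{B_j}\frac{e^{i\xi't}}{w(\xi)}\,d\xi\Bigr| .$$

Then $1-|t|/j\le\psi_j(t)\le1$. By Plancherel's theorem, $\psi_j\in L^2$ and

$$\int\|\psi_j(\cdot+y)-\psi_j\|_2^2\,Q(dy)\le\frac{(2\pi)^2}{j^2}\int_{B_j}\frac{Cw(\xi)}{w(\xi)^2}\,d\xi=\frac{(2\pi)^2C}{j}.\qquad\square$$

PROOF OF THEOREM 4.2(ii). We use a separation argument of the kind underlying Stein's condition [17]. If no improvement exists, then $\phi_0$ is Bayes for some pair of priors. We show that the induced normal-model prior for volume must have a continuous density, whereas the $t$ law forces it to put too much mass near the origin.

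*Step 1: A cone of perturbations.* Let $\mathcal F$ be the convex cone of continuous, compactly supported functions $f(y,u)$ on $\mathbb R^d\times\mathbb R^p$ such that $f\le0$ for $|u|^2<c$ and $f\ge0$ for $|u|^2\ge c$. Put

$$\Delta(x,v,z,t)=f\bigl((t,v)/\sqrt s,\ (x-t)/\sqrt s\bigr).$$

When $|f|\le1$, $\phi_0+\Delta$ is a scale equivariant procedure.

Write $\zeta=(\theta,\tau)$ and $m=n+p$. The functions $a$ and $b$ are linear in $f$, and have the forms $a_f(\zeta/\sigma)$ and $b_f(\zeta/\sigma)$. Conditioning on $\sqrt S=\varrho$ when $\sigma=1$ gives positive constants $C_1,C_2$ such that

$$\begin{aligned}a_f(\zeta)&=C_1\iint E f\bigl((\theta,\tau+G_q)/\varrho,\ u\bigr)\,\varrho^{m-1}e^{-\varrho^2(1+|u|^2)/2}\,d\varrho\,du,\\ b_f(\zeta)&=C_2\iint E f\bigl((\zeta+G_d)/\varrho-(u,0),\ u\bigr)\,\varrho^{m-1}e^{-\varrho^2/2}\,d\varrho\,du .\end{aligned}\tag{A.2}$$

Both functions are continuous. Since $f$ has compact support, the integrands vanish unless $|\zeta|\le C(\varrho+|G|)$, where $G$ is the normal vector involved. Hence $|a_f(\zeta)|+|b_f(\zeta)|\le C_fe^{-|\zeta|^2/C_f}$ for some $C_f$. By dominated convergence, the functions $\bar a_f$ and $\bar b_f$ of (4.1) are continuous on the compact half sphere

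$$H=\{(\zeta,\sigma):|\zeta|^2+\sigma^2=1,\ \sigma\ge0\}.$$

They are also homogeneous in $(\zeta,\sigma)$. It therefore suffices to find $f\in\mathcal F$ with $\bar a_f>0>\bar b_f$ on $H$. Suppose that there is none.

*Step 2: Separation.* The cone $\{(\bar a_f,-\bar b_f):f\in\mathcal F\}$ is disjoint from the open cone of strictly positive pairs in $C(H)^2$. By the Hahn–Banach and Riesz theorems, there are finite nonnegative measures $\Pi_1,\Pi_2$ on $H$, not both zero, with $\int\bar a_f\,d\Pi_1\le\int\bar b_f\,d\Pi_2$ for all $f\in\mathcal F$.

Let $P_1$ and $P_2$ be the images under $(\rho,\zeta,\sigma)\mapsto\rho\zeta$ of

$$\rho^{\nu-1}e^{-\sigma^2\rho^2/2}\,d\rho\,d\Pi_1\qquad\text{and}\qquad\rho^{\nu-p-1}e^{-\sigma^2\rho^2/2}\,d\rho\,d\Pi_2 .$$

Then

$$\int a_f\,dP_1\le\int b_f\,dP_2\qquad\text{for all }f\in\mathcal F.\tag{A.3}$$

On $H$ we have $\max(|\zeta|,\sigma)\ge2^{-1/2}$, so both measures have polynomial growth: $P_i(|\zeta|\le x)\le C(1+x)^\nu$. We also have $|\zeta|\le1$ and $\sigma\le1$ on $H$, so

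$$P_2(|\zeta|\le x)\ge\frac{e^{-1/2}\,\Pi_2(H)}{\nu-p}\;x^{\nu-p},\qquad0<x\le1.\tag{A.4}$$

*Step 3: Equality on the boundary.* For a test function $T$ on $\mathbb R^d$, write $T_l=T(\cdot/l)$ and $Q(T)=\int T\,dQ$. If $Q$ has polynomial growth, so does the measure $\mathcal SQ$ defined by

$$\mathcal SQ(T)=\int_0^\infty Q(T_\varrho)\,\varrho^{m-1}e^{-\varrho^2/2}\,d\varrho .$$

Let $\mathcal N^\theta_w$ and $\mathcal N^\tau_w$ be the centered normal laws on $\mathbb R^d$ with variance $w$ in each $\theta$ coordinate, respectively each $\tau$ coordinate, and variance zero in the others.

Fix $u_0$ with $|u_0|^2=c$, and let $T\ge0$ be continuous with compact support. In (A.3) take $f=T(y)e(u)$, where $e$ is a continuous probability density with compact support in $\{|u|^2>c\}$. Then take $f=-T(y)e(u)$, with $e$ supported in $\{|u|^2<c\}$.

After integration over $\zeta$ and $\varrho$, the factors multiplying $e(u)$ in (A.2) are continuous in $u$. Shrinking the support of $e$ to $u_0$ therefore gives two opposite inequalities, and so an equality. On replacing $\varrho$ by $\varrho/\sqrt\gamma$ in the first line of (A.2), this equality reads

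$$\mathcal SQ_1(T)=\mathcal SQ_2\bigl(T(\cdot-(u_0,0))\bigr)\qquad\text{whenever }|u_0|^2=c.\tag{A.5}$$

Here

$$Q_1=P*\mathcal N^\tau_\gamma,\qquad Q_2=P_2*\mathcal N^\theta_1*\mathcal N^\tau_1,$$

and $P$ is a positive multiple of the image of $P_1$ under $\zeta\mapsto\sqrt\gamma\,\zeta$.

*Step 4: Invariance in $\theta$.* Let $Q$ be a difference of measures of polynomial growth, and let $T$ be a Schwartz function. Then

$$\mathcal SQ(T_l)=0\ \text{ for all large }l\quad\Longrightarrow\quad Q(T_\varrho)=0\ \text{ for all }\varrho>0.\tag{A.6}$$

Indeed, $Q(T_\varrho)$ is continuous in $\varrho$ and bounded by a power of $1+\varrho$, and

$$l^m\,\mathcal SQ(T_l)=\int_0^\infty Q(T_\varrho)\,\varrho^{m-1}e^{-\varrho^2/(2l^2)}\,d\varrho .$$

The right side is a Laplace transform evaluated at $1/(2l^2)$. If it vanishes on an interval, it vanishes identically, and uniqueness gives (A.6).

Taking $u_0$ to be $\pm\sqrt c$ times a coordinate vector in (A.5) shows that $\mathcal SQ_2$ has period $2\sqrt c$ in each $\theta$ coordinate. As a tempered distribution, it thus has a Fourier series in $\theta$ with frequencies in the lattice $(\pi/\sqrt c)\mathbb Z^p$.

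Let $T(\theta,\tau)=T^{(1)}(\theta)T^{(2)}(\tau)$ be a Schwartz function, where the Fourier transform of $T^{(1)}$ has compact support not containing 0. For large $l$, the Fourier support of $T^{(1)}_l$ misses the lattice, so $\mathcal SQ_2(T_l)=0$. By (A.6), $\mathcal SQ_2(T)=0$. Choosing the Fourier support near a single nonzero lattice point shows that the corresponding coefficient of the series is zero. Hence $\mathcal SQ_2$ is invariant under all translations of $\theta$.

Now (A.5) gives $\mathcal SQ_1=\mathcal SQ_2$, and (A.6) gives $Q_1=Q_2$. Applying (A.6) to $\theta$ derivatives of Schwartz functions shows that $Q_2$ is also invariant under translations of $\theta$.

*Step 5: The contradiction.* Convolution with a normal law is injective on tempered distributions, because its characteristic function is smooth and has no zeros. So $P_2$ is invariant under translations of $\theta$, and $P_2*\mathcal N^\theta_w=P_2$ for every $w$.

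The equality $Q_1=Q_2$ becomes $P*\mathcal N^\tau_\gamma=P_2*\mathcal N^\tau_1$. Since $\gamma=1+c$, injectivity gives $P_2=P*\mathcal N^\tau_c$. Consequently

$$P_2=P_2*\mathcal N^\theta_c=P*N_d(0,cI).$$

It follows that $\Pi_2\ne0$, since otherwise $P$, and hence $\Pi_1$, would also vanish. It also follows that $P_2$ has a continuous Lebesgue density, so $P_2(|\zeta|\le x)=O(x^d)$ as $x\to0$. Because $\nu-p<d$, this contradicts (A.4). □
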